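\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Ricci pinched manifolds]{Ricci pinched manifolds of non-negative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Topping showed that PIC1 pinching forces a complete manifold of non-negative complex sectional curvature to be flat or compact. We weaken both hypotheses to their classical counterparts: in every dimension $n\geq 3$, a complete manifold with non-negative sectional curvature and pinched Ricci curvature is flat or compact. No upper curvature bound or volume growth is assumed. In particular, a complete manifold of dimension at least three whose sectional curvature is positive and pointwise $\delta$-pinched is compact, however small $\delta>0$ may be.
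\end{abstract}

\maketitle

\section{Introduction}

Hamilton's pinching conjecture states that a complete three-manifold with $\Ric\geq\e\,\scal\cdot g\geq0$ is flat or compact. It was proved by Chen and Zhu \cite{CZ} for bounded non-negative sectional curvature, and in general through the work of Lott \cite{Lott}, Deruelle-Schulze-Simon \cite{DSS1} and Lee-Topping \cite{LT1}. Lee and Topping then gave the following version in higher dimensions.

\begin{thm}[{\cite[Theorem 1.2]{LT2}}]\label{LT}
Let $(M^n,g)$, $n\geq3$, be complete with non-negative complex sectional curvature. If $\Rm-\e_0\,\scal\cdot I\in \mathrm{C_{PIC1}}$ for some $\e_0>0$, then $(M,g)$ is flat or compact.
\end{thm}

Here $I$ is the curvature tensor of the unit sphere, and $\mathrm{C_{PIC1}}$ is the cone of curvature tensors whose product with a line has non-negative isotropic curvature. Such tensors have non-negative Ricci curvature, so PIC1 pinching implies Ricci pinching. Non-negative complex sectional curvature implies non-negative sectional curvature. In this paper we show that these two consequences suffice.

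\begin{thm}[Main theorem]\label{main}
Let $(M^n,g)$, $n\geq3$, be a complete connected manifold of non-negative sectional curvature such that
\begin{equation}\label{pinch}
\Ric\geq\e\,\scal\cdot g
\end{equation}
for some $\e>0$. Then $(M,g)$ is flat or compact.
\end{thm}

For $n\geq4$ these hypotheses are much weaker than those of Theorem \ref{LT}. The non-flat closed manifolds admitted by Theorem \ref{LT} are all diffeomorphic to spherical space forms \cite{LT2}. Theorem \ref{main} admits every closed manifold with $\sec\geq0$ and $\Ric>0$.

Let us compare with the work that followed \cite{LT2}. Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST}, building on \cite{DSS2}, removed the hypothesis on complex sectional curvature from Theorem \ref{LT} while keeping PIC1 pinching. Ni has asked whether \eqref{pinch} with $\Ric\geq 0$ forces a complete manifold to be Ricci flat or compact; see \cite{Ni}. Deng and Ji \cite{DJ} answered this for K\"ahler manifolds. Chan and Lee \cite{CL2} proved volume growth and gap theorems that offer a route to Ni's question when the complex sectional curvature is non-negative. Theorem \ref{main} answers the question for all manifolds of non-negative sectional curvature, a class that the Ricci flow does not preserve when $n\geq4$.

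We actually need the pinching only near infinity.

\begin{thm}\label{split}
Let $(M^n,g)$, $n\geq3$, be complete, connected and non-compact with $\sec\geq0$, and suppose that \eqref{pinch} holds outside a compact set $K$. Then the universal cover of $M$ splits off a line. Consequently $g$ is flat outside $K$.
\end{thm}

In particular $\Ric$ cannot be positive at any point. This removes the K\"ahler hypothesis from a compactness theorem of Liu and Ni \cite{LN}. One cannot expect flatness inside $K$, as is seen from the product of a smoothed two-dimensional cone with a flat torus.

\begin{rem}
We do not settle Ni's question without a sign on the sectional curvature. The theorem of \cite{DLSST} allows some negative sectional curvature, so for $n\geq 4$ neither it nor Theorem \ref{main} contains the other. Our proof uses none of the pinching theorems above.
\end{rem}

The next consequence follows from Theorem \ref{LT} when $\delta>\frac14$; see also Brendle and Schoen \cite[Theorem 7.4]{BS}.

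\begin{cor}\label{delta}
Let $(M^n,g)$, $n\geq3$, be complete and connected, and let $\delta>0$. If $0\leq\delta\max\sec_x\leq\min\sec_x$ at every $x\in M$, then $(M,g)$ is flat or compact.
\end{cor}

Our strategy is to replace the preservation of pinching under Ricci flow by the contracted Bianchi identity. When $\sec\geq0$, the Einstein tensor is non-negative and divergence free. This leads to a monotonicity formula for the scalar curvature, and \eqref{pinch} strictly improves its exponent. At small scales the improvement gives a Morrey estimate, which lets us smooth the end of $M$ by a short Ricci flow. At large scales it shows that the curvature of a counterexample cannot decay faster than quadratically on average. The end must then collapse, and one-forms on it satisfy a Hardy inequality. But the cross-sections of the end are homotopy spheres, and collapsed spheres carry almost closed one-forms that violate this inequality.

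Several ingredients have precedents. Limits of curvature as a measure were studied by Lebedeva and Petrunin \cite{LP}, and Lemma \ref{bianchi} is an elementary result in that spirit, using the distance coordinates of Alexandrov geometry. Chan and Lee \cite{CL1} ran the Ricci flow under Morrey-type smallness without non-collapsing. We localise the flow by Hochard's conformal completion \cite{Ho}, and we lift by the exponential map of a later metric as in \cite{DLSST}. Lemma \ref{soul} adapts a theorem of Guijarro and Petersen \cite{GP}. The principle that two-connectedness obstructs collapse with positive curvature is due to Petrunin-Tuschmann \cite{PT1} and Fang-Rong \cite{FR}. Small eigenvalues of forms under collapse go back to Colbois and Courtois \cite{CC}.

\section{Convex functions and the Einstein tensor}

This section collects the tools used throughout. From now on $(M,g)$ is as in Theorem \ref{split}, and we may assume $\e\leq\frac1n$. Unless stated otherwise, constants $c,C>0$ may depend on $(M,g)$ and $\e$, but not on the point or scale under consideration.

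Since $\sec\geq0$, we have $|\Rm|\leq C(n)\scal$. The Einstein tensor $G=\frac12\scal\cdot g-\Ric$ satisfies
$$G\geq0,\qquad \dv G=0,\qquad \tr G=\tfrac{n-2}2\,\scal,$$
the first because $G(e,e)$ is a sum of sectional curvatures of planes in $e^\perp$. Where \eqref{pinch} holds, for orthonormal $e_1,e_2$ we also have
\begin{equation}\label{Gpinch}
G\leq(\tfrac12-\e)\,\scal\cdot g,\qquad G(e_1,e_1)+G(e_2,e_2)\geq\e\,\scal.
\end{equation}

By Greene and Wu \cite{GW}, a locally Lipschitz function with a one-sided Hessian bound can be approximated by smooth functions. The errors in the values, the gradient bound and the Hessian bound can be made smaller than any given positive continuous function. Hence if $\nabla^2u\geq-\Lambda g$ in the barrier sense and $\varphi\geq0$ is Lipschitz with compact support, then
\begin{equation}\label{Gsub}
\int G(\nabla\varphi,\nabla u)\leq\Lambda\int\varphi\tr G .
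\end{equation}

Fix $o\in M$, let $r=d(o,\cdot)$, and let $u_0$ be the supremum of the Busemann functions $\lim_{s\to\infty}(s-d(\gamma(s),\cdot))$ of the rays $\gamma$ from $o$. Then $u_0$ is convex and $1$-Lipschitz \cite{CG}, and $u_0/r\to1$ at infinity by Toponogov's theorem. Smoothing $u_0$ and $r^2/2$, we obtain smooth functions $b$ and $\rho^2/2$ such that, as $r\to\infty$,
\begin{equation}\label{brho}
\begin{gathered}
b/r\to1,\qquad\rho/r\to1,\qquad|\nabla b|,|\nabla\rho|\leq1+o(1),\\
\nabla^2b\geq-o(r^{-1})g,\qquad\nabla^2(\rho^2/2)\leq(1+o(1))g.
\end{gathered}
\end{equation}
These imply
\begin{equation}\label{grad}
|\nabla b|\to1,\qquad|\nabla b-\nabla\rho|\to0.
\end{equation}
Indeed, by almost convexity, the derivative of $b$ at the end of a minimising geodesic from $o$ to $x$ is at least $1-o(1)$. Along the geodesic leaving $x$ in the direction of $\nabla b$, both $b$ and $\rho$ therefore increase by $\theta r-o(r)$ over a length $\theta r$, for any small fixed $\theta$. The upper Hessian bound then gives $\langle\nabla\rho,\nabla b\rangle\geq1-C\theta-o(1)$ at $x$.

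We write $A(s,t)=\{s\leq b\leq t\}$ and
$$V(t)=\Vol\{b\leq t\},\qquad S(t)=\int_{\{b\leq t\}}\scal,\qquad k(x,s)=s^2\fint_{B(x,s)}\scal .$$
Bishop-Gromov comparison will be used without comment. If a smooth function $u$ has a one-sided Hessian bound $\Lambda$ on $B(x,2s)$, then testing $\Delta u$ against a cut-off function gives
\begin{equation}\label{L1}
\fint_{B(x,s)}|\nabla^2u|\leq C(n)\big(\Lambda+s^{-1}\sup|\nabla u|\big).
\end{equation}
Finally, the tensor $T_w=\Delta w\cdot g-\nabla^2w$ has divergence $-\Ric(\nabla w)$. So for $\chi$ of compact support,
\begin{equation}\label{ibp}
\int\chi\,\Ric(\nabla u,\nabla w)=\int\chi\langle T_w,\nabla^2u\rangle+\int T_w(\nabla u,\nabla\chi).
\end{equation}

\begin{lma}\label{small}
As $r(x)\to\infty$ we have $k(x,s)\leq Cs/r(x)+o(1)$, uniformly in $0<s\leq r(x)/10$.
\end{lma}

\begin{proof}
Put $R=r(x)$. On $B(x,4s)$ we have $\nabla^2b\geq-2g/R$, $\nabla^2\rho\leq2g/R$ and $|\nabla b-\nabla\rho|\leq\delta=o(1)$. Testing $\Delta b=\Delta\rho+\dv(\nabla b-\nabla\rho)$ against a cut-off function, and using \eqref{L1} for $\rho$, we obtain
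$$\fint_{B(x,2s)}|\nabla^2b|\leq C\Big(\frac1R+\frac\delta s\Big),\qquad\fint_{B(x,2s)}|\nabla^2\rho|\leq\frac Cs.$$
The one-sided bounds give $\langle T_b,\nabla^2\rho\rangle\leq CR^{-1}(|\nabla^2b|+|\nabla^2\rho|+R^{-1})$, and pinching gives $\Ric(\nabla\rho,\nabla b)\geq\frac\e2\scal$. Now apply \eqref{ibp} with $u=\rho$, $w=b$ and a cut-off function on $B(x,2s)$.
\end{proof}

We also need \eqref{ibp} for radial test functions.

\begin{lma}\label{radial}
Let $f_i:M_i\to(a,a')\Subset(0,\infty)$ be proper smooth functions on Riemannian manifolds, with $|\nabla f_i|\to1$ uniformly. Integrate against constant multiples of the volume measures for which $\int(1+|\nabla^2f_i|)$ is bounded. Let $w_i=f_i^2/2$, and let $v_i$ be smooth with $|\nabla v_i-\nabla w_i|\to0$ uniformly. If $\chi\in C_c^\infty(\log a,\log a')$ and its derivatives are evaluated at $\log f_i$, then
\begin{align*}
\int\chi\,\Delta w_i&=-\int\chi'+o(1),\\
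\int\chi\,\Ric(\nabla v_i,\nabla w_i)&=\int\chi\langle T_{w_i},\nabla^2v_i\rangle-\int(\chi''+\chi')+o(1).
\end{align*}
\end{lma}

\begin{proof}
The first formula is an integration by parts. Dropping the index, the last term of \eqref{ibp} equals
$$\int\chi'\big(\Delta w-1-f\,\nabla^2f(\nabla f,\nabla f)\big)+o(1).$$
Apply the first formula to $\chi'$, and note that
$$2\int\chi'f\,\nabla^2f(\nabla f,\nabla f)=-\int\dv(\chi'f\nabla f)\,(|\nabla f|^2-1)=o(1).\qedhere$$
\end{proof}

\begin{lma}\label{avr}
If $\lim_{t\to\infty}t^{-n}V(t)>0$, then $S(2t)-S(t)=o(t^{n-2})$.
\end{lma}

\begin{proof}
Apply Lemma \ref{radial} to $t^{-2}g$ as $t\to\infty$, with $f=b/t$, $v=\rho^2/2t^2$ and $\chi\geq0$. We have $T_w\geq-o(1)$ and $\nabla^2v\leq1+o(1)$, and both tensors are bounded in $L^1$ by \eqref{L1}. Thus $\int\chi\langle T_w,\nabla^2v\rangle\leq(n-1)\int\chi\Delta w+o(1)$, and
$$\int\chi\,\Ric(\nabla v,\nabla w)\leq-\int(\chi''+n\chi')+o(1).$$
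The push-forward of the volume measure under $\log f$ converges to a multiple of $e^{n\tau}d\tau$, so the right-hand side tends to zero. Pinching completes the proof.
\end{proof}

\section{A priori estimates under Ricci pinching}

In this section we improve Lemma \ref{small} to a power decay and use it to smooth the end of $M$. We first show that the Bianchi identity survives uniform convergence to the Euclidean metric, however small the curvature is. Let $\B_s\subset\R^n$ be the open ball of radius $s$ about the origin, and let $D$ denote Euclidean differentiation.

\begin{lma}\label{bianchi}
Let $g_i$ be smooth metrics on $\B_{10}$ that satisfy $\sec\geq0$ and \eqref{pinch} and converge uniformly to the Euclidean metric. Suppose $a_i:=\int_{\B_1}\scal_{g_i}\,dv_i>0$. After passing to a subsequence, $a_i^{-1}\scal_{g_i}dv_i$ converges weakly on $\B_1$ to a measure $\nu$, and there is a measure $\G$ on $\B_1$, with values in the symmetric matrices, such that:
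\begin{enumerate}
\item[(i)] $0\leq\G\leq(\frac12-\e)\nu\,\mathrm{Id}$ and $\tr\G=\frac{n-2}2\nu$;
\item[(ii)] $\int\langle\G,DZ\rangle=0$ for every $Z\in C_c^\infty(\B_1;\R^n)$;
\item[(iii)] if $w_i$ are smooth, uniformly Lipschitz and uniformly semiconvex with respect to $g_i$, and converge uniformly to a smooth $w$, then $a_i^{-1}\langle G_{g_i},\nabla^2w_i\rangle dv_i\rightharpoonup\langle\G,D^2w\rangle$ on $\B_1$, with locally bounded total variation.
\end{enumerate}
\end{lma}

\begin{proof}
For $p\in\B_3$ let $q_p=\frac12d_{g_i}(p,\cdot)^2$, suppressing the index $i$. On $\B_3$ we have $\nabla^2q_p\leq g_i$ and $q_p\to\frac12|x-p|^2$.

We begin with the convergence of gradients. Let $x_i\to x\in\overline\B_1$, and let $\xi_j^\pm$ be the initial direction of a minimising geodesic from $x_i$ to $x_i\pm e_j$. These geodesics converge to segments. If uniformly semiconcave functions $w_i$ converge uniformly to $w\in C^1$, then any supergradients $\zeta_i$ of $w_i$ at $x_i$ therefore satisfy
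\begin{equation}\label{super}
\langle\zeta_i,\xi_j^\pm\rangle\geq\pm\partial_jw(x)-o(1).
\end{equation}
Taking $w_i=q_{x_i+e_k}$ gives first $\xi_k^++\xi_k^-\to0$, and then $\langle\xi_j^+,\xi_k^+\rangle\to\delta_{jk}$. Hence \eqref{super} improves to $\langle\zeta_i,\xi_j^+\rangle\to\partial_jw(x)$ when the $w_i$ are uniformly Lipschitz. The functions $y_j=q_0-q_{e_j}+\frac12$ converge to the coordinates, and we conclude that
\begin{equation}\label{gradconv}
\langle\nabla y_j,\nabla y_k\rangle\to\delta_{jk},\qquad\nabla w_i-\sum_j\partial_jw\,\nabla y_j\to0\qquad\text{in }L^\infty(\B_1).
\end{equation}
By a change of sign the same holds for semiconvex $w_i$.

Let $\G_{jk}$ be a subsequential weak limit of $a_i^{-1}G_{g_i}(\nabla y_j,\nabla y_k)dv_i$. Then (i) follows from \eqref{Gpinch} and \eqref{gradconv}. For $0\leq\varphi\in C_c^\infty(\B_1)$, apply \eqref{Gsub} to $\varphi\circ y$ and $-q_p$. In the limit,
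$$\int\big\langle\G,D\big(\varphi\cdot(x-p)\big)\big\rangle=\int\G(D\varphi,x-p)+\int\varphi\tr\G\geq0.$$
Choose finitely many $p\in\B_3$ and smooth functions $\lambda_p\geq0$ on $\B_2$ with $\sum\lambda_p=1$ and $\sum\lambda_p(z)p=z$. If $|Z|\leq\frac12$ and $\zeta$ is a cut-off function equal to $1$ on the support of $Z$, then
$$Z(x)=\sum_p\zeta(x)\,\lambda_p(x-Z(x))\,(x-p).$$
Thus $\int\langle\G,DZ\rangle\geq0$. The same applies to $-Z$, which proves (ii).

Finally, \eqref{gradconv} and (ii) give
$$a_i^{-1}\int(\varphi\circ y)\langle G_{g_i},\nabla^2w_i\rangle dv_i\to-\int\G(D\varphi,Dw)=\int\varphi\langle\G,D^2w\rangle.$$
Since $\langle G_{g_i},\nabla^2w_i\rangle\geq-C\,\scal_{g_i}$, the total variations are locally bounded. We may therefore replace $\varphi\circ y$ by $\varphi$, which proves (iii).
\end{proof}

We will twice use the following form of monotonicity. Let $\mathfrak s$ be a measure on $[0,1)$ of mass at most one, and let $N\geq3$. Suppose that
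\begin{equation}\label{mono}
(N-2)\int\chi\,d\mathfrak s\leq-(1-2\e)\int s\chi'(s)\,d\mathfrak s
\end{equation}
for all smooth non-increasing $\chi$ that are constant near $0$ and vanish near $1$. Then $\sigma^{-p}\int\chi(s/\sigma)\,d\mathfrak s$ is non-decreasing in $\sigma\in(0,1]$ for $p=\frac{N-2}{1-2\e}\geq N-2+2\e$. Letting $\chi$ approach the indicator function of $[0,1)$, we find
\begin{equation}\label{half}
\mathfrak s([0,\tfrac12])\leq2^{-(N-2+2\e)}.
\end{equation}

\begin{lma}\label{decay}
There is $\eta_1(n,\e)>0$ such that if a metric on $\B_{10}$ satisfies $\sec\geq0$ and \eqref{pinch} and is $\eta_1$-close in $C^0$ to the Euclidean metric, then
$$s^{2-n}\int_{\B_s}\scal\leq C(n)\,s^\e\int_{\B_1}\scal\qquad\text{for }s\in(0,1].$$
\end{lma}

\begin{proof}
By scaling and iteration it suffices to prove $\int_{\B_{1/2}}\scal\leq2^{-(n-2+\e)}\int_{\B_1}\scal$. If this fails along a sequence with $\eta_1\to0$, apply Lemma \ref{bianchi} and take $Z=\chi(|x|)x$. The push-forward of $\nu$ under $|x|$ then satisfies \eqref{mono} with $N=n$, and \eqref{half} gives a contradiction.
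\end{proof}

Conversely, power decay allows us to run the Ricci flow for a definite time. No non-collapsing is needed.

\begin{prop}\label{flow}
There are positive constants $\eta_0$, $C$, $C_j$, depending only on $n$, $\e$ and $j$, with the following property. Let $U\subset M$ be bounded, let $\eta\leq\eta_0$, and write $U_R$ for the $R$-neighbourhood of $U$. Suppose $k(x,s)\leq\eta s^\e$ for all $x\in U_{1/\eta}$ and $s\leq1$. Then $U_{1/(4\eta)}$ carries a metric $g'$ with
$$e^{-C\eta}g\leq g'\leq e^{C\eta}g,\qquad|\nabla^j\Rm_{g'}|\leq C_j\Big(\sup_{U_{1/\eta}}k(\cdot,1)+e^{-1/\eta}\Big)\quad(j\geq0).$$
\end{prop}

\begin{proof}
Compose a smoothing of $d(U,\cdot)$ with a non-increasing cut-off function. This gives a smooth $\psi:M\to[0,1]$, equal to $1$ on $U_{1/(2\eta)}$ and supported in $U_{1/\eta}$, with $|\nabla\psi|\leq C\eta$ and $\nabla^2\psi\geq-C\eta^2g$. On $\{\psi>0\}$ the metric $h=\psi^{-2}g$ is complete. Its curvature is bounded, since
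$$|\Rm_h|_h\leq C\big(\psi^2\,\scal_g+\psi|\nabla^2\psi|+|\nabla\psi|^2\big).$$
On an $h$-ball of radius $10$ the function $\psi$ varies by at most a factor $2$. Thus at scales up to $1$, $h$ inherits from $g$ uniform volume doubling and local Sobolev inequalities. Using \eqref{L1} for $\psi$, we also obtain
\begin{equation}\label{hmorrey}
s^2\fint_{B_h(x,s)}|\Rm_h|\,dv_h\leq C\eta s^\e\qquad\text{for all }x\text{ and }s\leq1.
\end{equation}

Let $h(t)$ be Shi's Ricci flow \cite{Shi} from $h$, and suppose $|\Rm_{h(t)}|\leq t^{\e/2-1}$ on $(0,T]$ for some $T\leq1$. This bound is integrable in time, so the metrics $h(t)$ are uniformly equivalent to $h$. The kernel of $\partial_t-\Delta_{h(t)}$ then satisfies
$$H(x,t;y,0)\leq\frac C{\Vol_hB_h(x,\sqrt t)}\exp\Big(-\frac{d_h(x,y)^2}{Ct}\Big).$$
Indeed, the usual proof from Moser's mean value inequality and Davies' weighted $L^2$ estimate \cite[Chapter 5]{SC} applies to the equation and its conjugate. The only new terms in the energy inequalities are potentials bounded by $Ct^{\e/2-1}$, and these are removed by the bounded factors $\exp(\pm Ct^{\e/2})$.

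Since $(\partial_t-\Delta)|\Rm|\leq C|\Rm|^2$, the function $\exp(-Ct^{\e/2})|\Rm_{h(t)}|$ is a bounded subsolution. Hence
\begin{equation}\label{duhamel}
|\Rm_{h(t)}|(x)\leq C\int H(x,t;y,0)\,|\Rm_h|(y)\,dv_h(y)\leq C\eta\,t^{\e/2-1},
\end{equation}
where we covered by balls of radius $\sqrt t$ and used \eqref{hmorrey}. For small $\eta_0$ this improves the assumed bound. So the flow exists and satisfies \eqref{duhamel} up to time $1$, and $g'=h(1)$ satisfies the first conclusion.

For $x\in U_{1/(3\eta)}$ and $t\in[\frac12,1]$, the part of the integral in \eqref{duhamel} over $U_{1/(2\eta)}$ is at most $C\sup k(\cdot,1)$. The rest is at most $Ce^{-1/\eta}$ by the Gaussian bound. Shi's local derivative estimates finish the proof.
\end{proof}

Suppose $s^2|\Rm_{g'}|$ is small on a relatively compact ball $B_{g'}(x,10s)$. Then the $g'$-exponential map $\exp_x:\B_{10s}\to M$ is a local diffeomorphism, which we call a \emph{lifted chart}. For $F\geq0$ we have
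\begin{equation}\label{avg}
C^{-1}\fint_{\B_s}F\circ\exp_x\leq\fint_{B_{g'}(x,s)}F\leq C\fint_{\B_{3s}}F\circ\exp_x.
\end{equation}
To see this, let $m(y,s)$ count the preimages of $y\in B_{g'}(x,s)$ in $\B_s$. Lifting a minimising geodesic between $x$ and $y$ gives $m(y,s)\leq m(x,2s)\leq m(y,3s)$. Now integrate against $F$ and against $1$.

\begin{prop}\label{morrey}
If $r(x)$ is large and $s\leq r(x)/10$, then $k(x,s)\leq C(s/r(x))^\e$.
\end{prop}

\begin{proof}
Fix $\eta$ small compared with $\eta_0$ and $\eta_1$. Let $\ell(x)$ be the largest $\ell\leq r(x)$ such that $k(x,s)\leq\eta(s/\ell)^\e$ for all $s\leq\ell$. This function is locally bounded below away from $o$. By Lemma \ref{small} it suffices to bound $\ell/r$ from below near infinity.

Suppose instead that $r(x_i)\to\infty$ and $\ell(x_i)/r(x_i)\to0$. If $B(x_i,\ell(x_i)/\eta)$ contains a point where $\ell<\ell(x_i)/2$, move $x_i$ there, and repeat. This process stops, after a total displacement $o(r(x_i))$. Rescale so that $\ell(x_i)=2$. Then Proposition \ref{flow} applies with $U=\{x_i\}$, and in the resulting lifted chart $g$ is $\eta_1$-close to the Euclidean metric on $\B_{10}$. Lemma \ref{decay} and \eqref{avg} give
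$$k(x_i,s)\leq Cs^\e k(x_i,4)\qquad\text{for }s\leq4.$$
But $k(x_i,4)\to0$ by Lemma \ref{small}. So $\ell(x_i)\geq4$ for large $i$, a contradiction.
\end{proof}

\begin{cor}\label{smooth}
\textup{(i)} For every $\eta>0$ and all large $t$, there is a metric $g'$ on $A(t/4,4t)$ with $e^{-\eta}g'\leq t^{-2}g\leq e^\eta g'$ and $|\nabla^j\Rm_{g'}|\leq C(j,\eta)$ for all $j$.

\textup{(ii)} If $t_i\to\infty$ and $t_i^2S(t_i)/V(t_i)\to0$, then there are $a_i\to0$ and metrics $g_i'$ on $A(a_it_i,(1-a_i)t_i)$ such that $|t_i^{-2}g-g_i'|_{g_i'}\to0$ and $|\nabla^j\Rm_{g_i'}|\to0$ uniformly, for each $j$.
\end{cor}

\begin{proof}
Fix an annulus $U=A(at,a't)$. By Proposition \ref{morrey}, for small $\sigma$ we may apply Proposition \ref{flow} to $(\sigma t)^{-2}g$ with $\eta=C(a)\sigma^\e$. Scaling back gives (i). In case (ii), with $a'=1-a$, we have $\sup k(\cdot,\sigma t_i)\to0$ near $U$ for each fixed small $\sigma$. Hence
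$$\limsup_{i\to\infty}\,\sup|\nabla^j\Rm_{g_i'}|\leq C_j\sigma^{-2-j}\exp\big(-\sigma^{-\e}/C(a)\big).$$
Let $\sigma\to0$ and then $a\to0$, and diagonalise.
\end{proof}

Given such a metric $g'$, the \emph{mollification} of a function $F$ at scale $\sigma$ is
$$F_\sigma(x)=\int_{T_xM}F(\exp_x\sigma v)\,\phi(|v|)\,dv,$$
computed with $g'$. Here $\phi(|v|)\geq0$ is a fixed smooth kernel of unit mass with compact support in $\B_1$. In lifted charts in which $g'$ tends smoothly to the Euclidean metric, the kernel of this operator tends smoothly to that of Euclidean convolution.

\section{The structure of a pinched end}\label{end}

In this section we analyse a hypothetical counterexample to Theorem \ref{split}. We assume in addition that
\begin{equation}\label{star}
M\text{ is simply connected and contains no line.}
\end{equation}
The goal is the curvature lower bound of Proposition \ref{lower}.

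\begin{lma}\label{soul}
$M$ is diffeomorphic to $\R^n$.
\end{lma}

\begin{proof}
Otherwise the soul $\mathcal S$ is a closed simply connected manifold of positive dimension. By Serre \cite{Se}, its loop space $\Omega\mathcal S$ has a non-zero rational homology class in some degree $q\geq n$. There is $L$ such that, for any base point, this class is represented by a cycle of piecewise smooth loops of length at most $L$.

There is a smooth Riemannian submersion $M\to\mathcal S$ \cite{Pe,Wi}. Compose it with a lifted chart from Corollary \ref{smooth}(i), for very large $t$. We obtain a Riemannian submersion $\pi:\B_{3L}\to\mathcal S$, for a metric that is $2$-bi-Lipschitz to the Euclidean one. Let $F$ be the fibre through $0$. Taking endpoints of horizontal lifts from $0$ maps our cycle into $F$, and $v\mapsto(s\mapsto\pi(sv))$ maps $F$ into $\Omega\mathcal S$. Linear homotopy of paths in $\B_{3L}$ shows that the composition is homotopic to the original cycle. But $H_q(F)=0$ because $\dim F<n$, a contradiction.
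\end{proof}

Since $b$ is proper and has no critical points near infinity, it follows that $A(s,t)$ is homotopy equivalent to $S^{n-1}$ for large $s\leq t$.

\begin{lma}\label{section}
For large $t$ there is a smooth function $f$ on $A(t/2,2t)$ with $|f-b/t|\leq\frac1{100}$, and a metric on $\Sigma_t=\{f=1\}$, such that:
\begin{enumerate}
\item[(i)] $\Sigma_t$ is a homotopy sphere whose diameter, curvature and derivatives of curvature are bounded independently of $t$;
\item[(ii)] there is a diffeomorphism $(\mathrm{pr},f):\{0.6\leq f\leq1.4\}\to\Sigma_t\times[0.6,1.4]$ that is uniformly bi-Lipschitz with respect to $t^{-2}g$.
\end{enumerate}
Moreover, the asymptotic cone of $M$ is not a half-line.
\end{lma}

\begin{proof}
Take $g'$ from Corollary \ref{smooth}(i), and let $f=(b/t)_\sigma$. We claim that $|\nabla f|_{g'}\geq\frac12$ if $\eta$ and then $\sigma$ are fixed small enough and $t$ is large. Otherwise, blow up by $\sigma^{-1}$ in lifted charts along a sequence of counterexamples. After subtracting constants, $b/(\sigma t)$ subconverges to a $1$-Lipschitz function on $\R^n$. By \eqref{grad}, gradient lines of $b$ subconverge to a line along which this function has unit slope. So the limit is linear with unit gradient, and $|\nabla f|_{g'}\to1$, a contradiction.

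All derivatives of $f$ with respect to $g'$ are bounded. This gives the curvature bounds for the metric induced by $g'$ on $\Sigma_t$, and the flow of $\nabla f/|\nabla f|^2$ gives (ii). The product regions cut out by $f$ and by $b$ can be nested alternately, so $\Sigma_t$ is homotopy equivalent to $S^{n-1}$. It is connected and covered by the images under $\mathrm{pr}$ of boundedly many small balls, so its diameter is bounded.

If the asymptotic cone were a half-line, $\{b=t\}$ would lie in a ball of radius $o(t)$. Since $\mathrm{pr}$ maps this set onto $\Sigma_t$, we would have $\operatorname{diam}\Sigma_t\to0$. By Gromov's almost flat manifold theorem \cite{Gr}, $\Sigma_t$ would be aspherical, which is false because $n-1\geq2$.
\end{proof}

Next we show that the curvature cannot concentrate at the tip of the asymptotic cone.

\begin{lma}\label{hole}
We have $S(t)\to\infty$, and $S(t)\leq C\big(S(2t)-S(t)\big)$ for large $t$.
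\end{lma}

\begin{proof}
The asymptotic cone is the metric cone over the compact space $M(\infty)$ of rays from $o$, with the limiting comparison angle $\angle$ as distance. This space is not a point by Lemma \ref{section}, and its diameter is less than $\pi$ by \eqref{star}. Let $u_1,u_2$ be the Busemann functions of two rays representing distinct points $\xi_1,\xi_2$. By Toponogov's theorem, $u_j$ blows down to the function $r\cos\angle(\xi_j,\cdot)$ on the cone.

For $x$ far from $o$, consider minimising geodesics from $o$ to $x$, and from $x$ to a point approximating $2x$ in the cone. By \eqref{brho} and \eqref{grad}, both have direction $\nabla b+o(1)$ at $x$. Convexity along them gives $\langle\nabla u_j,\nabla b\rangle=u_j/r+o(1)$ almost everywhere, for $j=0,1,2$. So $\nabla u_0=\nabla b+o(1)$, and at almost every point near infinity one of the unit vectors $\nabla u_1,\nabla u_2$ makes an angle with $\nabla u_0$ that is bounded away from $0$ and $\pi$. By \eqref{Gpinch}, for some $t_0$,
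$$\sum_{j=0}^2G(\nabla u_j,\nabla u_j)\geq c\,\scal\qquad\text{almost everywhere on }\{b\geq t_0\}.$$

Let $\chi$ equal $1$ on $\{b\leq t\}$ and $0$ on $\{b\geq2t\}$, with $|\nabla\chi|\leq C/t$. Apply \eqref{Gsub} with $\Lambda=0$ and $\varphi=\chi^2(u_j+3t)$. Since $G\geq0$, the Cauchy-Schwarz inequality gives
$$\int\chi^2G(\nabla u_j,\nabla u_j)\leq4\int(u_j+3t)^2G(\nabla\chi,\nabla\chi)\leq C\int_{A(t,2t)}\scal.$$
Therefore $S(t)-S(t_0)\leq C(S(2t)-S(t))$. The lemma follows unless $M$ is flat outside a compact set. But by Petrunin and Tuschmann \cite{PT2}, a complete simply connected open manifold with $\sec\geq0$ and $|\Rm|=o(r^{-2})$ is the product of $\R^{n-2}$ and a surface. This is excluded by \eqref{star}.
\end{proof}

\begin{prop}\label{lower}
For large $t$ we have $\int_{A(t,2t)}\scal\geq c\,t^{-2}V(t)$.
\end{prop}

\begin{proof}
Put $\mu(t)=t^2S(t)/V(t)$. By Lemma \ref{hole}, $\mu>0$ on some interval $[t_*,\infty)$, and it suffices to show that $\liminf\mu>0$. Suppose not. Choose $t_i\to\infty$ with $\mu(t_i)=\min_{[t_*,t_i]}\mu\to0$. After passing to a subsequence, $V(st_i)/V(t_i)$ and $S(st_i)/S(t_i)$ converge pointwise on $(0,1]$ to monotone functions with
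\begin{equation}\label{SV}
S_\infty(s)\geq s^{-2}V_\infty(s)>0.
\end{equation}
We will find the exponent $N$ with which $V_\infty$ vanishes at $0$, and show that $S_\infty$ vanishes with an exponent larger than $N-2$.

Take $g_i'$ from Corollary \ref{smooth}(ii), and let $w_i=b^2/2t_i^2$. In lifted charts of a fixed small radius, both $g_i'$ and $t_i^{-2}g$ converge to the Euclidean metric. Any limit $w$ of the $w_i$ in such charts is also the limit of $\rho^2/2t_i^2$. By \eqref{brho}, \eqref{grad} and \eqref{gradconv},
$$0\leq D^2w\leq\mathrm{Id},\qquad|Dw|^2=2w.$$
Mollify $w_i$ at scales tending to zero sufficiently slowly. We obtain smooth functions $w_i'$ such that, with respect to $g_i'$ and uniformly on each $A(at_i,(1-a)t_i)$,
\begin{equation}\label{wprime}
w_i'-w_i\to0,\qquad|\nabla w_i'|^2-2w_i'\to0,\qquad-o(1)\leq\nabla^2w_i'\leq1+o(1).
\end{equation}
In particular $E_i:=\Delta w_i'-|\nabla^2w_i'|^2\geq-o(1)$.

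Fix a non-zero $\chi\in C_c^\infty(-1,0)$ with $0\leq\chi\leq1$. For $\tau<0$ define
$$J(\tau)=\int\chi(\log s-\tau)\,dV_\infty(s)\in(0,V_\infty(e^\tau)],\qquad N(\tau)=J'(\tau)/J(\tau).$$
Apply Lemma \ref{radial} to $g_i'$, with $f_i=(2w_i')^{1/2}$, $v_i=w_i'$ and $\chi_\tau=\chi(\log f_i-\tau)$, dividing volumes by $t_i^{-n}V(t_i)$. Since $\Ric_{g_i'}\to0$, we get
$$J'=\lim\int\chi_\tau\Delta w_i',\qquad J''=\lim\int\chi_\tau\big((\Delta w_i')^2+E_i\big).$$
Hence $0\leq N(\tau)\leq n$ and
\begin{equation}\label{variance}
N'(\tau)=\frac1{J(\tau)}\lim_{i\to\infty}\int\chi_\tau\big((\Delta w_i'-N(\tau))^2+E_i\big)\geq0.
\end{equation}
So $N:=\lim_{\tau\to-\infty}N(\tau)$ exists. By \eqref{SV}, $S_\infty(s)\geq s^{N-2+o(1)}$ as $s\to0$. This contradicts the following claim.

\begin{claim}
$\displaystyle\limsup_{s\to0}S_\infty(s/2)/S_\infty(s)\leq2^{-(N-2+2\e)}$.
\end{claim}

To prove the claim, let $s_j\to0$ and put $\hat t_j=s_jt_{i(j)}$, where $i(j)\to\infty$ very fast. It suffices to bound $\limsup S(\hat t_j/2)/S(\hat t_j)$. Rescale all the objects above so that $\hat t_j$ becomes the unit of length, and index them by $j$. Corollary \ref{smooth}(ii) and \eqref{wprime} now hold on every annulus $A(a\hat t_j,\hat t_j/a)$. The integral of $N'$ over $[\log s_j-L,\log s_j+L]$ tends to zero for each $L$. By \eqref{variance}, we may therefore also assume that the average of $(\Delta w_j'-N)^2+|E_j|$ over each such annulus tends to zero.

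By \eqref{avg}, every limit $w$ in lifted charts now satisfies $\Delta w=N$, and so is smooth. Interior $L^2$ estimates show that the Hessians of $w_j'$ converge strongly in $L^2_{\rm loc}$. Hence $|D^2w|^2=\Delta w$. Together with $0\leq D^2w\leq\mathrm{Id}$, this says that $D^2w$ is an orthogonal projection of rank $N$. Its image contains $Dw$, because $|Dw|^2=2w$.

We show next that $N\geq3$. Otherwise the level sets of every such $w$ have at most one non-zero principal curvature, and so are flat. Mollifying at sufficiently slowly shrinking scales, we can approximate $w_j$ by functions that subconverge smoothly in all lifted charts. As in Lemma \ref{section}, their level sets at height $\frac12$ are homotopy spheres of bounded diameter. Their curvature tends to zero, contradicting \cite{Gr}.

We return to the unsmoothed metrics $\hat t_j^{-2}g$, and use them to define
$$F_j=\langle G,\nabla^2w_j\rangle-\tfrac{N-2}2\,\scal.$$
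For any limit measure $\G$ in a lifted chart, Lemma \ref{bianchi}(i) gives
$$\langle\G,D^2w\rangle=\tr\G-\langle\G,\mathrm{Id}-D^2w\rangle\geq\tfrac{n-2}2\nu-\tfrac{n-N}2\nu=\tfrac{N-2}2\nu.$$
Fix an annulus and a small $\sigma>0$. Arguing by contradiction with Lemma \ref{bianchi}(iii), we deduce that uniformly for $x$ in the annulus,
\begin{equation}\label{local}
(F_j)_\sigma(x)\geq-o(1)\int_{|v|<1}\scal(\exp_x\sigma v)\,dv.
\end{equation}

Push forward the measures $\scal\,dv$ and $\langle G,\nabla^2w_j\rangle dv$ on $\{b<\hat t_j\}$ under $b/\hat t_j$, and divide both by the mass of the first. Call the results $\mathfrak s_j$ and $\lambda_j$. The negative part of $\lambda_j$ tends to zero, by \eqref{brho} and because $S(\hat t_j)\to\infty$. For $\chi$ as in \eqref{mono}, integration by parts and \eqref{Gpinch} give
\begin{equation}\label{flux}
\int\chi\,d\lambda_j\leq-\big(\tfrac12-\e+o(1)\big)\int s\chi'(s)\,d\mathfrak s_j.
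\end{equation}
So the $\lambda_j$ have locally bounded variation on $[0,1)$. We pass to weak limits $\mathfrak s$ and $\lambda\geq0$.

Now integrate \eqref{local} against $\zeta(b/\hat t_j)\,dv_{g_j'}$, where $0\leq\zeta\in C_c^\infty(0,1)$. The geodesic flow of $g_j'$ preserves the Liouville measure, so both averaging operators in \eqref{local} are self-adjoint and can be moved onto $\zeta$. Letting $j\to\infty$ and then $\sigma\to0$ gives $\lambda\geq\frac{N-2}2\mathfrak s$ on $(0,1)$. This holds on $[0,1)$ as well, since $\mathfrak s(\{0\})=0$ by Lemma \ref{hole}. Thus \eqref{flux} yields \eqref{mono}, and \eqref{half} proves the claim and the proposition.
\end{proof}

\section{Flatness under pinching}

We first convert Propositions \ref{morrey} and \ref{lower} into a Hardy inequality.

\begin{lma}\label{hardy}
Assume \eqref{star}. For large $t$ and every Lipschitz function $w$,
$$t^{-2}\int_{A(t,2t)}w^2\leq C\int_{A(0.9t,2.1t)}\big(|\nabla w|^2+\scal\cdot w^2\big).$$
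\end{lma}

\begin{proof}
Write $A=A(t,2t)$ and $\mathcal E=\int_{A(0.9t,2.1t)}|\nabla w|^2$, and let $w_s(x)$ be the mean of $w$ over $B(x,s)$. The set $A$ is connected and is covered by boundedly many balls of radius $t/100$. Chaining the Poincar\'e inequality on such balls, we find a constant $\bar w$ with
$$\int_A(w-\bar w)^2\leq Ct^2\mathcal E,\qquad\sup_A\,(w_{t/100}-\bar w)^2\leq Ct^2\mathcal E/V(t).$$
For $s\leq t/100$, the Poincar\'e inequality, Fubini's theorem and Proposition \ref{morrey} give
$$\int_A\scal\cdot(w_s-w_{s/2})^2\leq C\int_A\scal(x)\,s^2\fint_{B(x,s)}|\nabla w|^2\leq C(s/t)^\e\mathcal E.$$
Sum the square roots over dyadic $s$, and use $\int_A\scal\leq Ct^{-2}V(t)$. This gives $\int_A\scal\cdot(w-\bar w)^2\leq C\mathcal E$. By Proposition \ref{lower},
$$c\,t^{-2}V(t)\,\bar w^2\leq\int_A\scal\cdot\bar w^2\leq2\int_A\scal\cdot w^2+C\mathcal E,$$
and the lemma follows.
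\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
If the universal cover contains a line then it splits, so $\Ric$ has a kernel at every point. Then \eqref{pinch} forces $\scal=0$, and hence $\Rm=0$, outside $K$.

Suppose therefore that the universal cover contains no line. Then $\pi_1(M)$ is finite \cite{CG}, so after passing to the cover we may assume \eqref{star}. Proposition \ref{lower} and Lemma \ref{avr} give
\begin{equation}\label{collapse}
t^{-n}V(t)\to0.
\end{equation}
By Lemma \ref{section}, $\Vol(\Sigma_t)$ is comparable to $t^{-n}V(t)$. For $n=3$ this contradicts the Gauss-Bonnet theorem, so assume $n\geq4$. Apply Proposition \ref{forms} to arbitrary sequences $t\to\infty$. It follows that for all large $t$ there is a one-form $\alpha_t$ on $\Sigma_t$ with
\begin{equation}\label{alphat}
|d\alpha_t|\leq1,\qquad\inf_u\int_{\Sigma_t}|\alpha_t-du|^2\geq c\,\big(t^{-n}V(t)\big)^{1-4/n}.
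\end{equation}

Next we fix constants. Sum Lemma \ref{hardy} over dyadic annuli, and use Kato's inequality and \eqref{pinch}. We find $t_1$ and $C_1$ such that for all large $t$ and all Lipschitz one-forms $\omega$,
\begin{equation}\label{hardy2}
\int_{A(t_1,1.1t)}b^{-2}|\omega|^2\leq C_1\int_{\{b\leq1.16t\}}\big(|\nabla\omega|^2+\Ric(\omega,\omega)\big).
\end{equation}
Choose $\kappa>0$ with $32C_1\kappa^2\leq1$. Then choose $t_0$ so large that on $\{\rho\geq t_0\}$ we have $|\nabla\rho|\geq\frac12$ and $|\nabla\rho|^{-2}\nabla^2\rho\leq(1+\frac\kappa4)\rho^{-1}g$.

We now extend $\alpha_t$ inwards. Let $\lambda(s)\geq s$ be smooth, with $0\leq\lambda'\leq1$, equal to $0.8t$ for $s\leq0.7t$ and to $s$ for $s\geq0.9t$. On $\{t_0\leq\rho\leq1.3t\}$, let $\Theta$ move each point $x$ along the flow of $\nabla\rho/|\nabla\rho|^2$ to the level $\lambda(\rho(x))$. The Hessian bound gives $|d\Theta|\leq C(t/\rho)^{1+\kappa/4}$. So $\alpha=(\mathrm{pr}\circ\Theta)^*\alpha_t$ satisfies
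\begin{equation}\label{dalpha}
|d\alpha|^2\leq C\rho^{-4}(t/\rho)^\kappa.
\end{equation}
On $W=\{0.95\leq f\leq1.05\}$ we have $\alpha=\mathrm{pr}^*\alpha_t$. Hence \eqref{alphat} gives
\begin{equation}\label{big}
t^{-2}\inf_u\int_W|\alpha-du|^2\geq c\,V(t)^{1-4/n}.
\end{equation}

The fixed annulus $Q=\{t_0\leq\rho\leq2t_0\}$ is simply connected. After subtracting an exact form, we may thus assume $\int_Q|\alpha|^2\leq C\int_Q|d\alpha|^2\leq Ct^\kappa$. We cut $\alpha$ off within $Q$ and extend it by zero to $\{\rho\leq t_0\}$. Then \eqref{big} still holds, \eqref{dalpha} holds on $\{\rho\geq2t_0\}$, and $\int_Q|d\alpha|^2\leq Ct^\kappa$.

Let $\Omega=\{\tilde b\leq1.2t\}$, where $\tilde b$ is a very close smooth approximation of the convex function $u_0$. Solve a Neumann problem and subtract a further exact form, so that $\alpha$ is coclosed on $\Omega$ and has no normal component on $\partial\Omega$. This does not increase its $L^2$ norm. Put
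$$\varphi=\big(\min\{\max\{b,t_1\},t\}\big)^\kappa,\qquad\omega=\varphi\alpha.$$
The Bochner formula with boundary gives
\begin{align*}
\int_\Omega\big(|\nabla\omega|^2+\Ric(\omega,\omega)\big)+\int_{\partial\Omega}\mathrm{II}(\omega,\omega)
&=\int_\Omega\big(|d\omega|^2+|d^*\omega|^2\big)\\
&\leq2\int_\Omega\varphi^2|d\alpha|^2+8\kappa^2\int_{A(t_1,t)}b^{-2}|\omega|^2.
\end{align*}
By the choice of $\tilde b$, the negative part of the second fundamental form $\mathrm{II}$ is as small as we wish. The fixed vector field $\nabla b$ is uniformly transverse to $\partial\Omega$, so $\int_{\partial\Omega}|\omega|^2\leq C(t)\int_\Omega(|\omega|^2+|\nabla\omega|^2)$. Both $C(t)$ and our bound for $\int_\Omega|\omega|^2$ are independent of $\tilde b$. We may therefore assume that the boundary term is at least $-1-\frac12\int_\Omega|\nabla\omega|^2$. By \eqref{hardy2} and the choice of $\kappa$,
$$\frac1{4C_1}\int_{A(t_1,1.1t)}b^{-2}\varphi^2|\alpha|^2\leq1+2\int_\Omega\varphi^2|d\alpha|^2.$$
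Insert \eqref{big} on the left and \eqref{dalpha} on the right, and divide by $t^\kappa$. For all large $t$ we obtain
\begin{equation}\label{final}
t^\kappa V(t)^{1-4/n}\leq CZ(t),\qquad\text{where }Z(t):=\int_{\{b\leq2t\}}(1+r)^{\kappa-4}.
\end{equation}

On the other hand, \eqref{collapse} and \eqref{final} imply
$$Z(2t)-Z(t)\leq Ct^{\kappa-4}V(t)=C\big(t^{-n}V(t)\big)^{4/n}\,t^\kappa V(t)^{1-4/n}=o(Z(t)).$$
Thus $Z(t)=t^{o(1)}$. Since $n\geq4$, \eqref{final} gives $Z(t)\geq ct^\kappa$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{delta}]
For the theorem, apply Theorem \ref{split} with $K=\emptyset$. In the corollary we have $\Ric\geq(n-1)\delta\max\sec\cdot g\geq\frac\delta n\,\scal\cdot g$, so the theorem applies.
\end{proof}

\appendix

\section{Almost closed forms on collapsed spheres}

It remains to construct the forms used in \eqref{alphat}. The model is the connection form of a Berger sphere with short fibres.

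\begin{prop}\label{forms}
Let $\Sigma_i$ be Riemannian homotopy spheres of dimension $m=n-1\geq3$, with uniformly bounded diameter, curvature and derivatives of curvature. Suppose $v_i=\Vol(\Sigma_i)\to0$. Then along a subsequence there are smooth one-forms $\alpha_i$ and a constant $c>0$ such that
$$|d\alpha_i|\leq1,\qquad\inf_u\int_{\Sigma_i}|\alpha_i-du|^2\geq c\,v_i^{1-4/n}.$$
\end{prop}

\begin{proof}
We use the structure theory of Fukaya \cite{Fu} and Cheeger-Fukaya-Gromov \cite{CFG} in its form for simply connected manifolds; see \cite{Ro,PT1,FR}. Pass to a subsequence and change the metrics by a bounded bi-Lipschitz factor, keeping the curvature bounded. Then a torus $\T$ of dimension $l\geq1$ acts effectively and isometrically on each $\Sigma_i$. The induced action on the oriented orthonormal frame bundle $P_i$ makes it a principal $\T$-bundle $F_i:P_i\to Y$ over a fixed closed Riemannian manifold. The maps $F_i$ are almost Riemannian submersions, and their fibres have uniformly bounded second fundamental form. In particular, all fibres are flat tori of volume comparable to $v_i$.

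A torus acting effectively on a homology $m$-sphere has dimension at most $(m+1)/2$, by Borel's formula \cite[Chapter XIII]{Bo}. Thus $l\leq n/2$.

Since $m\geq3$, we have $H^1(P_i;\R)=H^2(P_i;\R)=0$ and $|\pi_1(P_i)|\leq2$. So transgression is an isomorphism $H^1(\T;\R)\to H^2(Y;\R)$. Fix closed two-forms $\omega_1,\dots,\omega_l$ on $Y$ with integer periods that represent a basis, and write $F_i^*\omega_j=d\beta_j$. The restrictions of the $\beta_j$ to a fibre are closed. They represent a basis $\xi_1,\dots,\xi_l$ of $H^1(\T;\R)$ that does not depend on the fibre. Twice any loop in a fibre bounds a disc in $P_i$, and this disc projects to a sphere in $Y$. Hence the periods of the $\xi_j$ lie in $\frac12\mathbb Z$.

Represent the $\xi_j$ by parallel forms on a given fibre $\T_y$. Then
$$\prod_j|\xi_j|\geq|\xi_1\wedge\dots\wedge\xi_l|\geq2^{-l}/\Vol(\T_y),$$
so $\sum_j|\xi_j|^2\geq cv_i^{-2/l}\geq cv_i^{-4/n}$.

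Now average each $\beta_j$ over $SO(m)$. This action is isometric and commutes with $\T$, so $d\beta_j$ stays uniformly bounded and $\xi_j$ is unchanged. On a flat torus, parallel forms minimise the $L^2$ norm in their class. Integrating over the fibres, we find that one of these forms, say $\beta$, satisfies
\begin{equation}\label{beta}
\inf_u\int_{P_i}|\beta-du|^2\geq c\,v_i^{1-4/n}.
\end{equation}

It remains to descend to $\Sigma_i$. For $X\in\mathfrak{so}(m)$ with fundamental vector field $X^\#$, put $\mu(X)=\beta(X^\#)$. Invariance of $\beta$ gives
$$d\mu(X)=-\iota_{X^\#}d\beta,\qquad\mu([X_1,X_2])=d\beta(X_1^\#,X_2^\#).$$
Since $\mathfrak{so}(m)$ is spanned by commutators, $\mu$ and $d\mu$ are uniformly bounded. Let $\theta$ be the Levi-Civita connection form. The curvature bound shows that $\mu(\theta)$ and its exterior derivative are uniformly bounded. The form $\beta-\mu(\theta)$ is invariant and horizontal, so it is the pull-back of a form $\alpha_i$ on $\Sigma_i$ with $|d\alpha_i|\leq C$. Finally, $\int_{P_i}|\mu(\theta)|^2\leq Cv_i=o(v_i^{1-4/n})$, so \eqref{beta} passes to $\alpha_i$. Dividing $\alpha_i$ by a constant finishes the proof.
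\end{proof}

\end{document}
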